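# Prime Order Automorphisms of Irreducible Symplectic Manifolds of Arbitrary Deformation Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a symplectic automorphism of prime order $p$ of an irreducible symplectic manifold of dimension $2n$ satisfies $p=O(n(\log\log n)^{3/2})$. Nothing is assumed about the deformation type or the second Betti number, and the bound is optimal up to the double logarithm. A fixed component of positive dimension gives a bound which is linear in its codimension and independent of $n$. In each codimension only finitely many finite symplectic groups can fix a positive dimensional subvariety pointwise, and in codimension two they have order at most $3$. We apply these results to birational automorphisms, to torsion sections of lagrangian fibrations and to symplectic quotients.

## Introduction

Much is known about automorphisms of irreducible symplectic manifolds of the four known deformation types. In many cases they come from a $K3$ or abelian surface, and Mongardi and Wandel [MW] gave a lattice theoretic criterion for this to happen. The possible prime orders are small. Nikulin [Nik] showed that a symplectic automorphism of prime order $p$ of a $K3$ surface has $p\le 7$. For fourfolds of $K3^{[2]}$-type the bound is $11$, by Mongardi [Mon], and $23$ if non-symplectic automorphisms are allowed [BCMS]. The only known source of large primes is the generalised Kummer manifold of dimension $2n$, which has translations of order $n+1$.

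In higher dimensions these results rest on knowledge of the lattice $H^2(X,\mathbb Z)$ and of the kernel of $\operatorname{Aut}(X)\to O(H^2(X,\mathbb Z))$. For a manifold of unknown type neither is available. Recent bounds on $b_2$, due to Fu, Wang and Zheng [FWZ1, FWZ2], control the primes which act non-trivially on $H^2$. The kernel is finite and deformation invariant [HT]. If $b_2\ge5$, it is therefore bounded in each dimension by the finiteness theorem of Engel and Mauri [EM], but this gives no rate of growth.

Our main purpose is to show that, on any deformation type, prime orders grow hardly faster than on generalised Kummer manifolds.

**Theorem.** *There is an absolute constant $C$ with the following property. Let $X$ be an irreducible symplectic manifold of dimension $2n$ and let $g$ be a symplectic automorphism of prime order $p$. Then*
$$p\le Cn\,(\log\log 16n)^{3/2}.$$
*If $g$ fixes a class $x\in H^2(X,\mathbb Z)$ with $p\nmid\int_Xx^{2n}$, then $p\le Cn$. If in addition its fixed points are isolated, then $p\le 4n+3$.*

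This is Theorem 4.4. The last bound is attained for $n=1,2$, where it gives the primes $7$ and $11$ above. We do not know whether the double logarithm can always be removed.

When the fixed locus is not finite, the dimension of $X$ plays no role.

**Theorem.** *Let $G$ be a finite group of symplectic automorphisms of an irreducible symplectic manifold. Assume that $G$ fixes pointwise an irreducible subvariety of positive dimension and of codimension at most $2c$. Then $|G|$ is bounded in terms of $c$ alone, and every prime divisor of $|G|$ is at most $Cc$. If $c=1$, then $|G|\le3$.*

The proof is given in Theorems 3.2 and 3.4. The linear growth in $c$ and the bound $3$ are optimal. For induced automorphisms of Hilbert schemes and generalised Kummer manifolds, the statement in codimension two is part of the classification by Bertini, Grossi, Mauri and Mazzon [BGMM].

Together with the bounds on $b_2$, which are used nowhere else, we obtain the following (Corollaries 5.1 and 5.2).

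**Corollary.** *A birational automorphism of prime order $p$ of an irreducible symplectic manifold of dimension $2n$, symplectic or not, satisfies $p\le Cn(\log\log16n)^{3/2}$. The same holds for a torsion section of prime order of a lagrangian fibration.*

The method starts from the observation of Rozansky and Witten [RW] and Kapranov [Kap] that the curvature of $X$ behaves like the bracket of a Lie algebra. Hitchin and Sawon [HS] used this to study characteristic numbers. Along a fixed component, an automorphism of order $N$ grades this Lie algebra by $\mathbb Z/N$, and the norms of the components of the bracket define a function on $(\mathbb Z/N)^2$. We show that, in small codimension, the Jacobi identity makes this function almost invariant under $SL_2(\mathbb Z)$. By Selberg's spectral gap theorem its support must then be large, which bounds the codimension from below. Isolated fixed points carry no such structure, and we treat them through the arithmetic of the holomorphic Lefschetz formula.

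Section 1 collects the background. In Section 2 we work out the Jacobi identity on a fixed component. Section 3 deals with fixed components of positive dimension, and Section 4 with isolated fixed points. Section 5 contains the applications.

Manifolds are not assumed to be projective. Dimensions are complex, and all constants implied by $\ll$ and $O(\cdot)$ are absolute.

## 1. Preliminaries

### 1.1. Symplectic automorphisms and their fixed loci

An *irreducible symplectic manifold* is a simply connected compact Kähler manifold $X$ such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$. We write $\dim X=2n$. The algebra $H^*(X,\mathcal O_X)$ is $\mathbb C[\bar\sigma]/(\bar\sigma^{n+1})$, and each Kähler class contains a unique Ricci-flat metric, whose holonomy is $Sp(n)$ [Bea].

Let $g$ be a symplectic automorphism of finite order $N$. We always use the Ricci-flat metric in a $g$-invariant Kähler class. Then $g$ is an isometry preserving the three complex structures $I,J,K$. Hence a connected component $F$ of the fixed locus $X^g$ is a totally geodesic hyperkähler submanifold, not necessarily irreducible. We write
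$$\dim F=2m,\qquad \operatorname{codim}F=2c .$$

Put $\zeta=e^{2\pi i/N}$. We have a parallel orthogonal decomposition
$$E:=T_X|_F=\bigoplus_{\lambda\in\mathbb Z/N}E_\lambda ,$$
where $g$ acts on $E_\lambda$ by $\zeta^\lambda$ and $E_0=T_F$. The form $\sigma$ pairs $E_\lambda$ perfectly with $E_{-\lambda}$, and $J$ exchanges these two bundles. The ranks $r_\lambda$ satisfy $r_\lambda=r_{-\lambda}$ and $\sum_{\lambda\ne0}r_\lambda=2c$. Recall also that a finite group of automorphisms acts faithfully on the tangent space at any of its fixed points.

We will need the following result of Verbitsky.

**Theorem 1.1** ([Ver]). *On a compact hyperkähler manifold, all but countably many of the complex structures in the twistor sphere have the following property: every closed analytic subvariety is also analytic for $I$, $J$ and $K$.*

### 1.2. The curvature and the Atiyah class

We refer to [RW], [Kap] and [HS] for this subsection. Let $\pi=\sigma^{-1}$ be the Poisson tensor. We rescale $\sigma$ and use local unitary frames of $T_X$ in which $(\pi^{ab})$ is a real orthogonal skew-symmetric matrix. Repeated indices are summed.

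The curvature of $X$ is given by a smooth section $\Phi=(\Phi_{abcd})$ of $S^4\Omega_X$. With a suitable normalisation it is real, that is,
$$\pi^{aa'}\pi^{bb'}\pi^{cc'}\pi^{dd'}\Phi_{a'b'c'd'}=\overline{\Phi_{abcd}}. \tag{1.1}$$
The operator $J$ identifies $(1,0)$-forms with $(0,1)$-forms. Applying it to the first index of $\Phi$, we obtain a $\bar\partial$-closed $(0,1)$-form $\alpha=(\alpha_{abc})$ with values in $S^3\Omega_X$. Up to a constant, it represents the Atiyah class of $T_X$.

**Theorem 1.2** (Jacobi identity, [RW], [Kap]). *The $S^4\Omega_X$-valued $(0,2)$-form*
$$\pi^{ef}\left(\alpha_{eab}\wedge\alpha_{fcd}+\alpha_{eac}\wedge\alpha_{fbd}+\alpha_{ead}\wedge\alpha_{fbc}\right)$$
*is $\bar\partial$-exact.*

On a hyperkähler manifold of dimension $2m>0$, any two $(1,0)$-forms $\xi,\xi'$ satisfy
$$J\xi\wedge J\xi'\wedge\sigma^m\wedge\bar\sigma^{m-1}=\gamma_m\,\pi^{st}\xi_s\xi'_t\ \mathrm{vol} \tag{1.2}$$
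for a constant $\gamma_m\ne0$. Indeed, both sides are non-zero $Sp(m)$-invariant bilinear forms.

### 1.3. Expansion in $SL_2(\mathbb Z)$

Let $S,T$ be the generators of $SL_2(\mathbb Z)$ given by
$$S(\lambda,\mu)=(\lambda,\mu-\lambda),\qquad T(\lambda,\mu)=(\lambda-\mu,\mu).$$
The orbits of $SL_2(\mathbb Z)$ on $(\mathbb Z/N)^2$ are the sets $O_d$ of elements of order $d$, for $d\mid N$. We have
$$|O_d|=d^2\prod_{q\mid d,\ q\text{ prime}}(1-q^{-2})>d^2/2 .$$
By Selberg's theorem [Sel], the congruence quotients of $SL_2(\mathbb Z)$ form a family of expanders, see [Lub, Ch. 4]. We use this in the following form.

**Theorem 1.3.** *There is an absolute constant $h>0$ such that, for all $N$, all $d\mid N$ and all $A\subset O_d$ with $|A|\le|O_d|/2$,*
$$|SA\,\triangle\,A|+|TA\,\triangle\,A|\ge h|A| .$$

Let $f\colon O_d\to\mathbb R_{\ge0}$ be supported on at most half of $O_d$. Applying the theorem to the sets $\{f>t\}$ and integrating over $t>0$ gives
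$$h\sum f\le\sum|f-f\circ S|+\sum|f-f\circ T|. \tag{1.3}$$

## 2. The Jacobi Identity on a Fixed Component

In this section $g$ is a symplectic automorphism of order $N>1$, and $F$ is a component of $X^g$ with $m>0$. We use frames adapted to the decomposition of $E$, and write $a\in\lambda$ if the $a$-th basis vector lies in $E_\lambda$. Since $\Phi$ is $g$-invariant, a component $\Phi_{abcd}$ vanishes along $F$ unless the weights of its four indices add up to zero.

Let $\pi_\lambda$ be the component of $\pi$ in $E_\lambda\otimes E_{-\lambda}$. It is parallel, hence holomorphic, and $\pi_\lambda^{ab}=-\pi_{-\lambda}^{ba}$.

**Definition 2.1.** For $\lambda,\mu\in\mathbb Z/N$ we set
$$w(\lambda,\mu)=\int_F\ \sum_{s\in0,\ a\in\lambda,\ b\in\mu,\ e\in-\lambda-\mu}|\Phi_{sabe}|^2\ \mathrm{vol},$$
$$k_\lambda=w(\lambda,0),\qquad W=\sum_{(\lambda,\mu)\ne(0,0)}w(\lambda,\mu).$$
We denote by $x_\lambda$ the smooth section of $S^2\Omega_F$ with $(x_\lambda)_{se}=\pi_\lambda^{ab}\Phi_{seab}$, and by $(\ ,\ )$ the $L^2$ product of such sections.

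The number $w(\lambda,\mu)$ is non-negative and depends only on the unordered triple $\{\lambda,\mu,-\lambda-\mu\}$. By (1.1) it does not change if all three signs are reversed. Up to normalisation, $k_\lambda$ is the squared $L^2$ norm of the curvature of $E_\lambda$, and $x_\lambda$ is the first Chern form of $E_\lambda$. We have $x_{-\lambda}=-x_\lambda$, and the Cauchy–Schwarz inequality gives
$$\|x_\lambda\|^2\le r_\lambda k_\lambda . \tag{2.1}$$

The next identity is the analogue of the classical relation between the structure constants of a semisimple Lie algebra along a root string.

**Proposition 2.2.** *For all $\lambda,\mu\in\mathbb Z/N$,*
$$w(\lambda,\mu)-w(\lambda,-\mu)=w(\lambda,\mu)-w(\lambda,\mu-\lambda)=(x_\lambda,x_\mu).$$

*Proof.* The pairs $(\lambda,-\mu)$ and $(\lambda,\mu-\lambda)$ define the same triple, which gives the first equality.

Restrict the form in Theorem 1.2 to $F$ and contract it with the holomorphic tensor $\pi_\lambda^{ab}\pi_\mu^{cd}$. The result is a $\bar\partial$-exact $(0,2)$-form on $F$, so its integral against $\sigma^m\bar\sigma^{m-1}$ vanishes. By (1.2), this says
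$$\int_F\pi_0^{st}\pi^{ef}\pi_\lambda^{ab}\pi_\mu^{cd}\left(\Phi_{seab}\Phi_{tfcd}+\Phi_{seac}\Phi_{tfbd}+\Phi_{sead}\Phi_{tfbc}\right)\mathrm{vol}=0 .$$
By (1.1), the second term is $w(\lambda,\mu)$. Since $\pi_\mu^{cd}=-\pi_{-\mu}^{dc}$, the third is $-w(\lambda,-\mu)$. Finally, contracting (1.1) with $\pi_\mu$ gives
$$\overline{(x_\mu)_{se}}=\pi^{st}\pi^{ef}(x_{-\mu})_{tf}=-\pi^{st}\pi^{ef}(x_\mu)_{tf}.$$
So the first term is $-(x_\lambda,x_\mu)$. ∎

The following consequence is reminiscent of the very strange formula for finite order automorphisms of simple Lie algebras [Kac].

**Corollary 2.3.** *For every unit $j\in(\mathbb Z/N)^\times$,*
$$W=3\sum_{\lambda\ne0}\frac{k_\lambda}{\sin^2(\pi j\lambda/N)}+\frac32\,\Big\|\sum_{\lambda\ne0}\cot(\pi j\lambda/N)\,x_\lambda\Big\|^2 .$$

*Proof.* Put $\varphi(\lambda)=\cot(\pi j\lambda/N)$ for $\lambda\ne0$ and $\varphi(0)=0$. This function is odd, so Proposition 2.2 gives
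$$2\sum_{\lambda,\mu}\varphi(\lambda)\varphi(\mu)w(\lambda,\mu)=\Big\|\sum_\lambda\varphi(\lambda)x_\lambda\Big\|^2 .$$
Let $\nu=-\lambda-\mu$ and consider
$$\varphi(\lambda)\varphi(\mu)+\varphi(\mu)\varphi(\nu)+\varphi(\nu)\varphi(\lambda).$$
If $\lambda,\mu,\nu$ are all non-zero, it equals $1$ by the addition formula for the cotangent. On the triple $\{\lambda,-\lambda,0\}$ it equals $-\varphi(\lambda)^2$. By the symmetry of $w$ we get
$$3\sum_{\lambda,\mu}\varphi(\lambda)\varphi(\mu)w(\lambda,\mu)=W-3\sum_{\lambda\ne0}k_\lambda\left(1+\varphi(\lambda)^2\right),$$
and the claim follows. ∎

So far we have not used that $X$ is irreducible. It enters through the next statement.

**Proposition 2.4.** *The normal bundle of $F$ is not flat, that is, $k_\lambda>0$ for some $\lambda\ne0$.*

*Proof.* Suppose that $k_\lambda=0$ for all $\lambda\neq0$. Then $W=0$ by (2.1) and Corollary 2.3.

We first show that $\pi_1(F)$ is finite. Consider the $\bar\partial$-closed $(0,2)$-form
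$$\Theta_X=\pi^{ab}\pi^{cd}\pi^{ef}\alpha_{ace}\wedge\alpha_{bdf}$$
on $X$. Its class is $\tau\bar\sigma$ for some $\tau\in\mathbb C$. By (1.1) and (1.2), its integral against $\sigma^n\bar\sigma^{n-1}$ is $\gamma_n\int_X|\Phi|^2\ne0$, so $\tau\ne0$.

Since $W=0$, the restriction of $\alpha$ to $F$ takes values in $S^3\Omega_F$. As $F$ is totally geodesic, $\Theta_X|_F$ is then the form $\Theta_F$ built in the same way from the curvature of $F$. Thus $\Theta_F^m$ represents the non-zero class $\tau^m\bar\sigma^m|_F$. It follows that no finite étale cover of $F$ has a flat torus as a factor, since otherwise $\Theta_F^m$ would vanish identically. By the Beauville–Bogomolov decomposition [Bea], $\pi_1(F)$ is finite.

Now replace $I$ by a complex structure as in Theorem 1.1, and $\sigma$ by the corresponding symplectic form. The submanifold $F$ is still complex and its normal bundle is still flat. Let $U$ be the universal cover of a tubular neighbourhood of $F$, and let $\widetilde F\subset U$ be the preimage of $F$. Then $\widetilde F$ is a simply connected compact Kähler manifold. Its normal bundle is therefore holomorphically trivial and has vanishing $H^1$. By Kodaira's theorem [Kod], $\widetilde F$ moves in a smooth family with tangent space $H^0(\mathcal O_{\widetilde F}^{\,2c})$. The members of this family are the leaves of a holomorphic foliation $\mathcal D$ on a neighbourhood of $\widetilde F$.

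The images of the leaves in $X$ are closed analytic subvarieties. By Theorem 1.1, $\mathcal D$ is stable under the quaternions. Hence its orthogonal complement for the metric coincides with its orthogonal complement for $\sigma$, and so is holomorphic. A holomorphic orthogonal splitting of the tangent bundle of a Kähler manifold is parallel. Thus the local holonomy of $X$ is reducible near $F$.

A Ricci-flat metric is real analytic, so its local holonomy equals its restricted holonomy [KN, Ch. II]. The latter is $Sp(n)$, which acts irreducibly. This is a contradiction, because $0<m<n$. ∎

## 3. Fixed Components of Positive Dimension

With $h$ as in Theorem 1.3, we set $C_1=\max\big(6,\ \pi\sqrt{8/(3h)}\,\big)$.

**Proposition 3.1.** *Let $g\ne\mathrm{id}$ be a symplectic automorphism of finite order, and let $F\subset X^g$ be a component of positive dimension and of codimension $2c$. Then some eigenvalue of $g$ on the normal bundle of $F$ has order at most $C_1c$.*

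*Proof.* Let $D$ be the smallest order of such an eigenvalue. We may assume $D\ge6c$. Put $k=\max_{\lambda\ne0}k_\lambda$, which is positive by Proposition 2.4. We bound $W$ from both sides.

Choose $\lambda\neq 0$ with $k_\lambda=k$, and let $d\ge D$ be its order. There is a unit $j$ with $j\lambda/N\equiv1/d$ modulo $\mathbb Z$. All terms in Corollary 2.3 are non-negative, so
$$W\ge\frac{3k}{\sin^2(\pi/d)}\ge\frac{3kD^2}{\pi^2}. \tag{3.1}$$

Next, $w(\lambda,\mu)$ vanishes unless $E_\lambda$ and $E_\mu$ are both non-zero. So the support of $w$ has at most $(2c+1)^2\le9c^2$ elements. Each of its non-zero elements has order at least $D$, and hence lies in an $SL_2(\mathbb Z)$-orbit with more than $D^2/2\ge18c^2$ elements. We may therefore apply (1.3) to the restriction of $w$ to every non-zero orbit. Using Proposition 2.2, the symmetry $w(\lambda,\mu)=w(\mu,\lambda)$ and (2.1), we obtain
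$$hW\le2\sum_{\lambda,\mu}|(x_\lambda,x_\mu)|\le2\Big(\sum_{\lambda\neq0}\|x_\lambda\|\Big)^2\le2k\Big(\sum_{\lambda\ne0}\sqrt{r_\lambda}\Big)^2\le8kc^2. \tag{3.2}$$
Comparing (3.1) and (3.2) gives $D^2\le8\pi^2c^2/(3h)$. ∎

**Theorem 3.2.** *Let $X$ be an irreducible symplectic manifold and let $G$ be a finite group of symplectic automorphisms. Assume that $G$ fixes pointwise an irreducible subvariety $Z$ with $\dim Z>0$ and $\operatorname{codim}Z\le2c$. Then the following hold:*

1. *Every prime divisor of $|G|$ is at most $C_1c$.*
2. *Every element of $G$ has order at most $C_1^{\,c}\,c!$.*
3. *The order of $G$ is bounded by a function of $c$ alone.*

*Proof.* For $g\in G\setminus\{\mathrm{id}\}$, the component $F$ of $X^g$ containing $Z$ has positive dimension and codimension at most $2c$. If $g$ has prime order $p$, all its eigenvalues on the normal bundle have order $p$. So (1) follows from Proposition 3.1.

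We prove (2) by induction on $c$, the case $c=0$ being trivial. Some eigenvalue of $g$ on the normal bundle of $F$ has order $d\le C_1c$. The component of $X^{g^d}$ containing $F$ then has codimension at most $2c-2$. By induction $g^d$ has order at most $C_1^{\,c-1}(c-1)!$.

Finally, $G$ acts faithfully on the normal space to $Z$ at a smooth point. Hence $G$ embeds in $GL_{2c}(\mathbb C)$, and its exponent is bounded by (2). By Jordan's theorem it has an abelian subgroup of bounded index. This subgroup is diagonalisable and has bounded exponent, so it has bounded order. ∎

**Example 3.3.** The linear growth in (1) cannot be improved. Let $A$ be an abelian surface, and let $g$ be the automorphism of the generalised Kummer manifold $K_{2p-1}(A)$ induced by a translation of order $p$. The subschemes consisting of two orbits form a fixed locus of dimension $2$. Its codimension is $2c$ with $c=2p-2$.

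In small codimension, Proposition 2.2 gives explicit results without Selberg's theorem.

**Theorem 3.4.** *Keep the assumptions of Theorem 3.2. If $c=1$, then $|G|\le3$. If $c\le3$, then every prime divisor of $|G|$ is at most $2c+1$.*

*Proof.* Let $g\in G$ have order $N>1$, and let $F$ be the component of $X^g$ containing $Z$. Proposition 2.2 with $\mu=\lambda$ reads
$$w(\lambda,\lambda)=k_\lambda+\|x_\lambda\|^2. \tag{3.3}$$
In particular, $k_\lambda>0$ implies $E_{-2\lambda}\ne0$.

Let $c=1$. After changing the generator of $\langle g\rangle$, the weights on the normal bundle are $\pm1$. We have $k_1>0$ by Proposition 2.4, so $-2\equiv0$ or $\pm1$ modulo $N$. Hence $N\le3$. Thus $G$ is a finite subgroup of $SL_2(\mathbb C)$ whose elements have order at most $3$. The non-cyclic finite subgroups of $SL_2(\mathbb C)$ contain elements of order $4$, so $|G|\le3$.

Now let $N=p$ be an odd prime, and let $\lambda\neq0$ satisfy $k_\lambda>0$. We claim that $k_{2\lambda}>0$. Otherwise $x_{2\lambda}=0$ by (2.1). By Proposition 2.2, the function $w(2\lambda,\cdot)$ is then invariant under translation by $2\lambda$, so it is constant and equal to $k_{2\lambda}=0$. But $w(2\lambda,-\lambda)=w(\lambda,\lambda)>0$ by (3.3), a contradiction.

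So the set $\{\pm\lambda:k_\lambda>0\}\subset\mathbb F_p^\times/\pm1$ is non-empty, has at most $c$ elements and is stable under doubling. Hence $p$ divides $2^j\pm1$ for some $1\le j\le c$. For $c\le3$ this gives $p\le2c+1$. ∎

## 4. Isolated Fixed Points

In this section $p$ is an odd prime and $\zeta=e^{2\pi i/p}$. Let $g$ be a symplectic automorphism of order $p$ with finitely many fixed points. The eigenvalues at $z\in X^g$ are of the form $\zeta^{\pm a_1},\dots,\zeta^{\pm a_n}$ with $a_i\in\mathbb F_p^\times$. For $k\in\mathbb F_p^\times$ we put
$$P_z(k)=\det(1-g^k\mid T_zX)=\prod_{i=1}^n|1-\zeta^{ka_i}|^2>0 .$$
Since $g$ acts trivially on $H^*(X,\mathcal O_X)$, the holomorphic Lefschetz formula [AB] gives
$$\sum_{z\in X^g}\frac1{P_z(k)}=n+1\qquad\text{for all }k\in\mathbb F_p^\times. \tag{4.1}$$

### 4.1. The bound $4n+3$

The following lemma is the standard bound for the minimum of Craig's lattices, see [CS, Ch. 8]. We recall its proof.

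**Lemma 4.1.** *Let $1\le \ell\le(p-1)/2$, and let $\beta$ be a non-zero element of $(1-\zeta)^\ell\,\mathbb Z[\zeta]$. Then $\operatorname{Tr}_{\mathbb Q(\zeta)/\mathbb Q}(\beta\bar\beta)\ge2\ell p$.*

*Proof.* Write $\beta=V(\zeta)$, where $V=\sum_{j\in\mathbb F_p}v_jt^j$ is a multiple of $(1-t)^\ell$ in $\mathbb Z[t]/(t^p-1)$. Then $\sum v_j=0$, so the trace equals $p\sum v_j^2$. Moreover $\sum_jv_jj^i=0$ in $\mathbb F_p$ for $1\le i<\ell$.

The positive and negative parts of $(v_j)$ thus define two disjoint non-empty multisets in $\mathbb F_p$, of the same size, whose first $\ell-1$ power sums agree. If their size were less than $\ell$, they would coincide by Newton's identities. Hence $\sum v_j^2\ge\sum|v_j|\ge2\ell$. ∎

**Proposition 4.2.** *If $g$ fixes a class $x\in H^2(X,\mathbb Z)$ with $p\nmid\int_Xx^{2n}$, then $p\le4n+3$.*

*Proof.* Let $G=\langle g\rangle$ and $s=|X^g|$. We first show that $s\ge2n+1$.

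Since $H^1(X,\mathbb Z)=0$ and $H^3(G,\mathbb Z)=0$, the class $x$ lifts to equivariant cohomology. Let $\tilde x\in H_G^2(X,\mathbb F_p)$ be the reduction of a lift. Its restriction to $z\in X^g$ is $\epsilon_zu$, where $\epsilon_z\in\mathbb F_p$ and $u$ generates $H^2(G,\mathbb F_p)$. If $s\le2n$, the class
$$\tilde x^{\,2n-s}\prod_{z\in X^g}(\tilde x-\epsilon_zu)$$
restricts to zero on $X^g$. By the localisation theorem it is killed by a power of $u$. As $u$ is not a zero divisor in $H^*(G,\mathbb F_p)$, the integral of this class over $X$ vanishes. But this integral is $\int_Xx^{2n}$ modulo $p$, a contradiction.

We may assume that $\ell=\frac{p-1}2-n$ is at least $1$. The quadratic Gauss sum $\mathfrak g$ has absolute value $\sqrt p$ and generates the ideal $(1-\zeta)^{(p-1)/2}$. For each fixed point $z$, we can therefore apply Lemma 4.1 to $\beta=\mathfrak g\big/\prod_i(1-\zeta^{a_i})$. This gives
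$$\sum_{k\in\mathbb F_p^\times}\frac1{P_z(k)}\ge p-1-2n .$$
Summing (4.1) over $k$, we obtain
$$(p-1)(n+1)\ge s\,(p-1-2n)\ge(2n+1)(p-1-2n).$$
This implies $p\le4n+3$. ∎

Equality holds for the automorphism of order $7$ of the quartic surface $w^4=x^3y+y^3z+z^3x$. It also holds for Mongardi's automorphism of order $11$ of the Fano variety of lines on a cubic fourfold [Mon]. The latter has five fixed points and preserves the Plücker class, of degree $108$.

### 4.2. The general case

Without a hypothesis on $H^2$, we still know from (4.1) that $X^g\ne\emptyset$ and that $P_z(k)\ge1/(n+1)$ for all $z$ and $k$. We exploit this one-sided inequality through the positivity of a third moment. Positivity of this kind is also used in work on Chowla's cosine problem, see [JMTZ].

**Lemma 4.3.** *Let $r\colon\mathbb F_p^\times\to\mathbb Z_{\ge0}$ be an even function with $\sum_ar(a)=2n>0$. Assume that*
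$$\prod_a|1-\zeta^{ak}|^{r(a)}\ge\frac1{n+1}\qquad\text{for all }k\in\mathbb F_p^\times .$$
*Then $p\ll n(\log\log16n)^{3/2}$.*

*Proof.* Taking $k=a^{-1}$ with $r(a)>0$ gives $(2\pi/p)^2\,4^{n-1}\ge1/(n+1)$. So $p$ is bounded for each $n$, and we may assume that $n$ is large and $p\ge2n+1$. Put $\delta=2n/(p-1)\le1$. We have to bound $\delta$ from below.

*Step 1: a third moment inequality.* The function
$$\nu(k)=\log(n+1)+\sum_ar(a)\log|1-\zeta^{ak}|$$
on $\mathbb F_p^\times$ is even and non-negative. Its mean is $M=\log(n+1)+\delta\log p\le2\log p$. For $j\in\mathbb F_p$ put
$$\psi(j)=\frac1p\sum_{k\ne0}\nu(k)\zeta^{jk}.$$
Then $\psi$ is real, $|\psi|\le M$, and
$$\sum_j\psi(j)^3=p^{-2}\sum_{k_1+k_2+k_3=0}\nu(k_1)\nu(k_2)\nu(k_3)\ge0 .$$
Writing $\psi_\pm=\max(\pm\psi,0)$, we deduce
$$\sum_{j\ne0}\psi_-(j)^3\le M^3+\sum_{j\ne0}\psi_+(j)^3. \tag{4.2}$$

Let $K(b)=\frac1p\sum_{k\ne0}\log|1-\zeta^k|\,\zeta^{bk}$, and let $*$ denote convolution on the group $\mathbb F_p^\times$. For $j\ne0$ we have
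$$\psi(j)=-\frac{\log(n+1)}p+(r*K)(j).$$
Note that $K(0)=(\log p)/p$. To compute $K(0)-K(b)$, expand $\log|1-t\zeta^k|$ in powers of $t$ and let $t\to1$. For $1\le b\le p-1$ this gives
$$K(b)=\frac{\log p}p-\sum_{i\ge0}\left(\frac1{2(ip+b)}+\frac1{2(ip+p-b)}-\frac1{ip+p}\right). \tag{4.3}$$
All terms of the series are positive, and those with $i\ge1$ add up to at most $1/p$. Hence
$$K(b)\le\frac{\log p}p,\qquad K(\pm1)\le\frac{\log p}p-\frac13,\qquad K(b)=-\frac1{2|b|}+O\Big(\frac{\log p}p\Big)\quad(0<|b|<p/2).$$
The first two inequalities give
$$\psi(j)\le\delta\log p-\tfrac23\,r(j)\qquad(j\ne0). \tag{4.4}$$
Since $\psi\ge-M$, it follows that $r(j)\ll\log p$.

*Step 2: a first bound.* Suppose that $\delta\log p\le1/3$. By (4.4) we have $\psi_-(j)\ge r(j)/3$ and $\psi_+(j)\le\delta\log p$ for $j\ne0$. Since $r$ takes integer values, (4.2) yields
$$\frac{2n}{27}\le\big(\log(n+1)+1\big)^3+2n\,\delta^2\log^3p .$$
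As $n$ is large, we conclude that
$$\delta\gg(\log p)^{-3/2}. \tag{4.5}$$
This also holds if $\delta\log p>1/3$. In particular $\log p\ll\log n$.

*Step 3: truncating the kernel.* For a character $\chi$ of $\mathbb F_p^\times$, write $\hat f(\chi)=\sum_{j\ne0}f(j)\chi(j)$. Let $\chi$ be non-trivial. Gauss sums have absolute value $\sqrt p$, so $|\hat\psi(\chi)|\le M\sqrt p$. If $\chi$ is odd, then $\hat r(\chi)=0$. If $\chi$ is even, then (4.3) gives $\hat K(\chi)=-L(1,\chi)$, so that
$$\hat\psi(\chi)=-\hat r(\chi)L(1,\chi).$$
For non-real $\chi$ we have the classical estimate $|L(1,\chi)|\gg1/\log p$, see [MV, Thm. 11.4]. Therefore
$$|\hat r(\chi)|\ll\sqrt p\,\log^2p\qquad\text{for all non-real }\chi. \tag{4.6}$$

Let $r'$ be obtained from $r$ by removing its components along the two real characters. Each of these components has absolute value at most $\delta$, so $r'$ is a real even function with $r'\ge r-2\delta$. The components of $\psi|_{\mathbb F_p^\times}$ along the real characters are $O(M/\sqrt p)$. For the trivial character, this follows from $\sum_{j\ne0}\psi(j)=-\psi(0)$. Hence
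$$\psi=r'*K+O(M/\sqrt p)\qquad\text{on }\mathbb F_p^\times .$$

Put $H=\lfloor\log^{12}p\rfloor$. Let $K'(b)=K(b)+1/(2|b|)$ for $0<|b|\le H$, and $K'(b)=K(b)$ otherwise. Then $\sum_{b\neq0}K'(b)^2\ll1/H$. By Parseval's identity and (4.6),
$$\sum_{j\ne0}(r'*K')(j)^2\ll\frac{p\log^4p}H .$$
Thus, for $j\ne0$,
$$\psi(j)=-\sum_{b=1}^H\frac{r'(j/b)}b+e(j)\le-r(j)+\varepsilon+e(j), \tag{4.7}$$
where $\varepsilon=2\delta(1+\log H)\ll\delta\log\log p$ and $\sum_{j\neq0}e(j)^2\ll p\log^{-8}p$.

*Step 4: conclusion.* If $\varepsilon>1/4$, then $\delta\gg1/\log\log p$ and we are done. Assume $\varepsilon\le1/4$, and call $j$ *bad* if $|e(j)|>\varepsilon$. By (4.5) there are $O(p\log^{-5}p)$ bad elements. Since $r$ and $|\psi|$ are $O(\log p)$, the bad elements contribute $O(p\log^{-2}p)$ to each of $\sum r(j)$ and $\sum\psi_+(j)^3$. This is $o(n)$, again by (4.5).

For the remaining $j$, inequality (4.7) gives $\psi_-(j)\ge r(j)/2$ and $\psi_+(j)\le2\varepsilon$. So (4.2) becomes
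$$\frac n4\le8p\,\varepsilon^3+o(n).$$
Hence $\delta\ll\delta^3(\log\log p)^3$, that is, $\delta\gg(\log\log p)^{-3/2}$. Since $\log p\ll\log n$, the lemma follows. ∎

We can now prove the main result.

**Theorem 4.4.** *Let $X$ be an irreducible symplectic manifold of dimension $2n$ and let $g$ be a symplectic automorphism of prime order $p$. Then*
$$p\ll n(\log\log16n)^{3/2}.$$
*If $g$ fixes a class $x\in H^2(X,\mathbb Z)$ with $p\nmid\int_Xx^{2n}$, then $p\ll n$. If in addition $X^g$ is finite, then $p\le4n+3$.*

*Proof.* We may assume that $p$ is odd. If $X^g$ has a component of positive dimension, then $p\le C_1n$ by Theorem 3.2. Otherwise (4.1) holds. The first claim then follows from Lemma 4.3, where $r(a)$ is the multiplicity of the eigenvalue $\zeta^a$ at a fixed point. The other two follow from Proposition 4.2. ∎

**Remark 4.5.** The translations of $K_{p-1}(A)$ have order $p=n+1$, so no bound can grow more slowly than $n$. The factor $(\log\log16n)^{3/2}$ is only needed when the fixed points are isolated and $p$ divides the top self-intersection of every invariant class.

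## 5. Applications

### 5.1. Birational automorphisms

A birational automorphism of $X$ acts on $H^2(X,\mathbb Z)$, and it is biregular if it preserves a Kähler class [Huy]. We use the following bounds on the second Betti number, of which all but Guan's are taken from recent preprints:

- $b_2(X)\le23$ for $n=2$ [Gua], for $n=3$ [FWWZ] and for $n\ge10$ [FWZ2, Thm. 1.1].
- $b_2(X)\le46$ for $n=4$, and $b_2(X)\le8n+13$ for $n\ge5$ [FWZ1, Thm. 1.1 and the remark following it].

In particular $b_2(X)\le85$ in every dimension.

**Corollary 5.1.** *Let $X$ be an irreducible symplectic manifold of dimension $2n$ with a birational automorphism $g$ of prime order $p$. Then $p\ll n(\log\log16n)^{3/2}$. If $p\nmid\int_Xx^{2n}$ for some $x\in H^2(X,\mathbb Z)$, then $p\ll n$.*

*Proof.* If $g$ acts non-trivially on $H^2(X,\mathbb Z)$, then $p-1\le b_2(X)\le85$. Otherwise $g$ preserves $\sigma$, every Kähler class and every integral class. It is then a symplectic automorphism, and Theorem 4.4 applies. ∎

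### 5.2. Lagrangian fibrations with a section

Let $X$ be projective and let $X\to B$ be a lagrangian fibration with a rational section. Its generic fibre is an abelian variety of dimension $n$ over $\mathbb C(B)$, whose rational points form the Mordell–Weil group of the fibration.

**Corollary 5.2.** *If the Mordell–Weil group has an element of prime order $p$, then $p\ll n(\log\log16n)^{3/2}$.*

*Proof.* Translation by this element is a birational automorphism of $X$ of order $p$. ∎

### 5.3. Symplectic quotients

Terminalisations of quotients $X/G$ are a main source of singular irreducible symplectic varieties, see [BGMM]. Their exceptional divisors lie over the singularities of codimension two.

**Corollary 5.3.** *Let $G$ be a finite group of symplectic automorphisms of an irreducible symplectic manifold $X$ of dimension $2n\ge4$. Then, in codimension two, $X/G$ has only transversal singularities of type $A_1$ or $A_2$. More generally, for $c<n$, the transversal singularities along the strata of codimension $2c$ belong to a finite list which depends only on $c$.*

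*Proof.* The transversal singularity along such a stratum is $\mathbb C^{2c}/G'$, where $G'\subset G$ fixes pointwise a submanifold of dimension $2n-2c>0$. By Theorem 3.2, the order of $G'$ is bounded in terms of $c$. So there are finitely many possibilities for the group and for its representation. For $c=1$ we apply Theorem 3.4. ∎

Both $A_1$ and $A_2$ occur for quotients of generalised Kummer fourfolds [BGMM]. The assumption $n\ge2$ is necessary, since the quotient of a $K3$ surface by a symplectic automorphism of order $7$ has singularities of type $A_6$.

## References

[AB] M. F. Atiyah, R. Bott, *A Lefschetz fixed point formula for elliptic complexes II*, Ann. of Math. 88 (1968).

[Bea] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).

[BGMM] V. Bertini, A. Grossi, M. Mauri, E. Mazzon, *Terminalizations of quotients of compact hyperkähler manifolds by induced symplectic automorphisms*, Épijournal Géom. Algébrique 9 (2025), Art. 14.

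[BCMS] S. Boissière, C. Camere, G. Mongardi, A. Sarti, *Isometries of ideal lattices and hyperkähler manifolds*, arXiv:1407.1814.

[CS] J. H. Conway, N. J. A. Sloane, *Sphere packings, lattices and groups*, Springer.

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[FWWZ] J. Fu, B. Wang, S. Wang, Z. Zheng, *A sharp bound for the second Betti number of hyperkähler sixfolds*, arXiv:2610.15803.

[FWZ1] J. Fu, S. Wang, Z. Zheng, *A linear bound for the second Betti number of hyperkähler manifolds*, arXiv:2611.39840.

[FWZ2] J. Fu, S. Wang, Z. Zheng, *The second Betti number of hyperkähler manifolds in high dimensions*, arXiv:2612.20935.

[Gua] D. Guan, *On the Betti numbers of irreducible compact hyperkähler manifolds of complex dimension four*, Math. Res. Lett. 8 (2001).

[HS] N. Hitchin, J. Sawon, *Curvature and characteristic numbers of hyper-Kähler manifolds*, Duke Math. J. 106 (2001).

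[HT] B. Hassett, Y. Tschinkel, *Hodge theory and Lagrangian planes on generalized Kummer fourfolds*, Mosc. Math. J. 13 (2013).

[Huy] D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. 135 (1999).

[JMTZ] Z. Jin, A. Milojević, I. Tomon, S. Zhang, *From small eigenvalues to large cuts, and Chowla's cosine problem*, arXiv:2509.03490.

[Kac] V. G. Kac, *Infinite-dimensional algebras, Dedekind's η-function, classical Möbius function and the very strange formula*, Adv. Math. 30 (1978).

[Kap] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compositio Math. 115 (1999).

[KN] S. Kobayashi, K. Nomizu, *Foundations of differential geometry I*, Interscience, 1963.

[Kod] K. Kodaira, *A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds*, Ann. of Math. 75 (1962).

[Lub] A. Lubotzky, *Discrete groups, expanding graphs and invariant measures*, Birkhäuser, 1994.

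[Mon] G. Mongardi, *On symplectic automorphisms of hyper-Kähler fourfolds of $K3^{[2]}$ type*, Michigan Math. J. 62 (2013).

[MV] H. L. Montgomery, R. C. Vaughan, *Multiplicative number theory I*, Cambridge Univ. Press, 2007.

[MW] G. Mongardi, M. Wandel, *Induced automorphisms on irreducible symplectic manifolds*, J. Lond. Math. Soc. 92 (2015).

[Nik] V. V. Nikulin, *Finite groups of automorphisms of Kählerian K3 surfaces*, Trudy Moskov. Mat. Obshch. 38 (1979).

[RW] L. Rozansky, E. Witten, *Hyper-Kähler geometry and invariants of three-manifolds*, Selecta Math. 3 (1997).

[Sel] A. Selberg, *On the estimation of Fourier coefficients of modular forms*, Proc. Sympos. Pure Math. 8 (1965).

[Ver] M. Verbitsky, *Tri-analytic subvarieties of hyperkähler manifolds*, Geom. Funct. Anal. 5 (1995).
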